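\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\def\A{{\mathbb A}} \def\P{{\mathbb P}} \def\Q{{\mathbb Q}}
\def\R{{\mathbb R}} \def\Z{{\mathbb Z}} \def\F{{\mathbb F}}
\def\d{\,{\rm d}} \def\e{{\rm e}} \def\ve{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Manin's conjecture for cubic hypersurfaces]{Manin's conjecture for cubic hypersurfaces\\ in 38 variables with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the number of rational points of bounded height on every irreducible cubic hypersurface over $\Q$ in at least $38$ variables which is not a cone. Nothing is assumed about the singular locus, the Hessian or the $h$-invariant. The leading constant is explicit and positive, and the power of the logarithm is the one predicted by Manin's conjecture. In this range the counting problem is thus solved in both of Davenport's alternatives.
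\end{abstract}

\subjclass[2020]{11D45, 11P55, 14G05}
\keywords{Cubic form; Manin's conjecture; singular hypersurface; circle method}
\maketitle

\section{Introduction}

\subsection{The result}
Throughout, $C\in\Z[x_1,\dots,x_n]$ is a cubic form with $n\ge10$, irreducible over $\Q$, such that the hypersurface $X\subset\P^{n-1}$ defined by $C=0$ is not a cone.

Choose a rational hyperplane on which $C$ has as many irreducible factors over $\Q$ as possible, counted with multiplicity. Let $e_1,\dots,e_{b_0}$ be the multiplicities of the distinct factors, and put
$$
b:=e_1+\dots+e_{b_0}\in\{1,2,3\}.
$$
Thus $b=1$ unless $C$ vanishes on a rational linear subspace of codimension two. Let $\mu$ be the Leray measure ${\rm d}x/{\rm d}C$ on the nonsingular real zeros of $C$, and define
\begin{equation}\label{const}
\begin{aligned}
\sigma_p&:=\lim_{k\to\infty}p^{-k(n-1)}\#\{x\bmod p^k:\ p^k\mid C(x)\},\\
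\mathscr C&:=\frac1{(b-1)!\,e_1!\cdots e_{b_0}!}\prod_p\Big(1-\frac1p\Big)^{b-1}\sigma_p,
\end{aligned}
\end{equation}
the primes being taken in increasing order.

Fix any norm $\nu$ on $\R^n$. On primitive integer vectors, $\nu(x)^{n-3}$ is an anticanonical height. For $U\subset X$ open, let $N_U(B)$ count the points of $U(\Q)$ of height at most $B$. Let $N_U^*(B)$ count all $x\in\Z^n$ lying over $U$ with $\nu(x)\le B$.

\begin{theorem}\label{thm1}
Let $n\ge38$. Then the product \eqref{const} converges and $\mathscr C>0$. For every sufficiently small dense open $U\subset X$ we have, as $B\to\infty$,
$$
N_U^*(B)\sim\mathcal C^*B^{n-3}(\log B)^{b-1},\qquad
N_U(B)\sim\mathcal C\,B(\log B)^{b-1},
$$
where
$$
\mathcal C^*:=\mathscr C\,\mu\{\nu\le1\}>0,\qquad
\mathcal C:=\frac{\mathcal C^*}{2(n-3)^{b-1}\zeta(n-3)}.
$$
Moreover $X$ has canonical singularities, and $b=r(X)+\gamma(X)$, where $r(X)$ is the rank of the divisor class group and $\gamma(X)$ is the number of crepant divisors over $\Q$.
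\end{theorem}

We discuss this first as a statement about cubic forms and then as a case of Manin's conjecture.

\subsection{Cubic forms}
Davenport \cite{Dav} and Heath-Brown \cite{HB14} proved that cubic forms in $16$, respectively $14$, variables have a non-trivial zero. Both proofs rest on a dichotomy. If few integer points give the Hessian a small rank, the circle method counts the zeros. If many do, a geometric argument produces a zero but no count. Bonolis, Browning, Glas and Wang \cite{BBGW} have now reached the optimal $10$ variables, again through a dichotomy. They ask for the weakest conditions under which an asymptotic formula holds.

Davenport and Lewis \cite{DL} obtained such a formula when the $h$-invariant, the least codimension of a rational subspace on which $C$ vanishes, is at least $17$. This condition can fail however large $n$ is. For arbitrary non-conical $X$, the best counting result that we know of in the literature is the lower bound $N_X^*(B)\gg B^{n-9}$ for $n\ge39$, due to Kumaraswamy and Rome \cite{KR}. Theorem \ref{thm1} replaces it by an asymptotic formula with the exponent $n-3$.

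The number $38$ is a limit of our method. We do not settle all forms with $10\le n\le37$, and in general we give no rate of convergence.

\subsection{Manin's conjecture}
For a Fano variety with canonical singularities the expected order of growth is $B(\log B)^{r(X)+\gamma(X)-1}$; see Batyrev and Tschinkel \cite{BT} and Yasuda \cite{Ya}. The class group is needed here in place of the Picard group because $X$ need not be $\Q$-factorial.

Highly singular cubics of dimension at least three have mostly been treated one family at a time. Examples are the Segre cubic \cite{Bre}, the fourfolds of \cite{BBS,BMW}, and the hypersurfaces $x^3=Q(y)z$ of Liu, Wu and Zhao \cite{LWZ} and Liu, Wen and Wu \cite{LWW}. A counting theory for the whole of the second alternative was called for in \cite{LWZ}, with the equations $x_1Q_1=x_2Q_2$ proposed as a first step. These are exactly our cases $b\ge2$.

\subsection{Outline of the proof of Theorem \ref{thm1}}
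Let $\Gamma$ be the symmetric trilinear form with $\Gamma(x,x,x)=6C(x)$. Suppose that $C$ vanishes on a rational subspace $\Lambda$. On each translate $x+\Lambda$ it is then a quadratic polynomial, whose Hessian $M_\Lambda(x)$ is the matrix of $\Gamma(x,\cdot,\cdot)$ on $\Lambda\cap\Z^n$. Call a symmetric matrix of linear forms \emph{regular} if its $3\times3$ minors have no common factor of positive degree. Allowing unimodular changes of variables, we distinguish five types.

\begin{itemize}
\item[(I)] $b=1$, and $\Gamma(h,k,\cdot)=0$ has $O(H^{2n-17})$ integer solutions with $|h|,|k|\le H$.
\item[(II)] $b=1$, and either
\begin{itemize}
\item[(a)] some $M_\Lambda$ is regular of generic rank at least $13$; or
\item[(b)] $C=y^{T}U(x)z+y\cdot L(x)+C_0(x,z)$, where $x=(x_1,x_2)$ and the pencil of matrices $U(x)$ has rank at least $7$ for all rational $x\ne0$.
\end{itemize}
\item[(III)] $b=1$ and $C=\sum_{j\le12}y_jQ_j(x)+C_0(x)$. In the rational span of the $Q_j$, no $4$-dimensional subspace has a common rational linear factor, and no $11$-dimensional subspace consists of forms of rank at most $4$.
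\item[(IV)] $C=C(t,u)$, where $t$ is a single variable and $C(0,u)$ has $b$ irreducible factors, and either
\begin{itemize}
\item[(a)] $M_\Lambda=tM_1$ with $\det M_1\neq0$ for some $\Lambda$ of dimension $9$; or
\item[(b)] $b=1$, $u=(y,v)$ and $C=t(y_1z_1+y_2z_2+y_3z_3)+C_0(t,v)$, where $t,z_1,z_2,z_3$ are independent linear forms in $(t,v)$.
\end{itemize}
\item[(V)] $b=2$, and for some $\Lambda$ of codimension two, $M_\Lambda(x)$ has rank at least $13$ for all complex $x\notin\Lambda$.
\end{itemize}

\begin{theorem}\label{thm2}
If $n\ge38$, then $C$ is of one of the types {\rm(I)--(V)}.
\end{theorem}

Put $A(p):=p^{1-n}\#\{x\bmod p:\ p\mid C(x)\}-1$.

\begin{theorem}\label{thm3}
Let $n\ge10$ and let $C$ be of one of these types. Then \eqref{const} converges to a positive limit. There is a Zariski closed cone $Y\subset\A^n$, not containing all complex zeros of $C$, such that
\begin{equation}\label{main}
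\sum_{\substack{x\in\Z^n\setminus Y\\ C(x)=0}}w(x/B)=\{\mathscr C\mu(w)+o(1)\}B^{n-3}(\log B)^{b-1}
\end{equation}
for every $w\in C_c^\infty(\R^n)$. Further,
\begin{equation}\label{Ap}
\sum_{p\le z}A(p)=(b_0-1)\log\log z+O(1).
\end{equation}
\end{theorem}

For example, Theorem \ref{thm3} covers the general equation $x_1Q_1=x_2Q_2$ as soon as $n\ge16$. It also covers $tQ(y)+C_0(t,v)=0$ whenever $Q$ has rank at least $9$.

Fibring $X$ into quadrics or linear spaces is the approach of \cite{LWZ} and \cite{KR}. The difficulty is that the coefficients of a fibre are at least as large as its variables, and that an asymptotic formula does not allow us to discard the fibres with bad reduction. Our main tool, in \S\ref{quad}, bounds the mean of a quadratic exponential sum by the height of the $3\times3$ minors of its matrix. This bound can be summed over all fibres with a loss of only $B^\ve$. It handles type (II), and also type (III) once the roles of $x$ and $y$ are exchanged. In types (IV) and (V) moduli as large as $B$ matter, and we divide out a factor of $C$ before applying the circle method.

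We write $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the distance to the nearest integer vector, and $c_q$ for Ramanujan's sum. In summations $t\sim T$ means $T<|t|\le2T$. The constant $\delta>0$ is small, $N$ is large, and both may change from line to line. By rescaling $B$ we may suppose that $w$ is supported in the Euclidean unit ball.

\section{Singularities and divisors}

\subsection{The crepant divisors}

\begin{lemma}\label{crepant}
$X$ is geometrically integral with canonical singularities, and $\gamma(X)=b-b_0$. If $b=3$, only one hyperplane attains $b$.
\end{lemma}

\begin{proof}
We work over $\overline\Q$. A product of three conjugate linear forms defines a cone, so $X$ is integral. The $n$ partial derivatives of $C$ are linearly independent.

At most one hyperplane section of $C$ is a form in three or fewer variables. Indeed, if $t_1=0$ and $t_2=0$ were two, their vertices would meet in a space of dimension at least $n-8\ge2$. For $k$ in this space the quadratic form $\Gamma(k,\cdot,\cdot)$ is a multiple of $t_1t_2$, which contradicts the independence.

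Let $Z$ be a component of the singular locus, of codimension $c\le3$ in $\P^{n-1}$. It is not linear, since otherwise $C\in(x_1,x_2,x_3)^2$ and $n\le9$. By Castelnuovo's bound, a variety of codimension $c$ which spans its ambient space lies on at most $\binom{c+1}2$ independent quadrics. So $Z$ does not span $\P^{n-1}$. Nor does it span a hyperplane: the section would have at most three independent partial derivatives, and its singular locus would be a union of proper linear subspaces.

Hence $c=3$, so $X$ is normal, and $Z$ is a non-linear hypersurface in a space $\Lambda=\{t=x_1=0\}$. The cubic $C|_\Lambda$ is singular along $Z$, so it vanishes, and $C=tQ+x_1Q'$. Both $Q$ and $Q'$ vanish on $Z$, so they are proportional on $\Lambda$. After a change of basis in $t,x_1$ we get
$$
C=tQ+x_1^2l,\qquad Z=\{t=x_1=Q=0\},
$$
where $l$ is linear and $Q|_\Lambda$ has rank at least $n-5$. By uniqueness the hyperplane $t=0$ is rational. Thus $Z$ exists if and only if $b>b_0$, and it is then unique. The transversal singularity is $A_1$ if $l\notin\langle t,x_1\rangle$. Otherwise it is $A_2$, with a tangent cone that splits over $\Q$. So exactly $b-b_0$ crepant divisors have centres of codimension two in $X$.

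Every singular point of $X$ is a double point. A general surface section through it is a normal cubic surface with a double point, so it has Du Val singularities \cite{BW}. By Elkik's theorem \cite{El}, $X$ and its general linear sections of dimension at least two through the point have rational, hence canonical, singularities.

Finally, suppose that a crepant divisor has a centre of codimension $d\ge3$. On a general linear section $X'$ of dimension $d$ we get a crepant divisor $E$ over a point. A general hyperplane section $H$ through this point is canonical, so the pair $(X',H)$ is canonical \cite[Theorem 7.9]{Ko}. The discrepancy of $E$ on $X'$ is then at least ${\rm ord}_EH\ge1$, a contradiction.
\end{proof}

\subsection{The class group and the real density}

\begin{lemma}\label{class}
We have $\sum_{p\le z}A(p)=(r(X)-1)\log\log z+O(1)$.
\end{lemma}

\begin{proof}
As $X$ has rational singularities, a resolution $\widetilde X$ has $h^{0,1}=h^{0,2}=0$. Deligne's theorem gives
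$$
\#\widetilde X(\F_p)=p^{n-2}\{1+\widetilde\chi(p)/p+O(p^{-3/2})\},
$$
where $\widetilde\chi$ is the Galois character of its geometric Picard group. We remove the exceptional divisors by the Lang--Weil estimate and note that $X$ has $O(p^{n-4})$ singular points. This gives the same formula for $X$, with the character $\chi$ of the geometric class group. Hence $A(p)=(\chi(p)-1)/p+O(p^{-3/2})$, and Chebotarev's theorem completes the proof.
\end{proof}

The next lemma is a real version of a known property of rational singularities; compare \cite{AA}.

\begin{lemma}\label{real}
The measure $\mu$ is finite on bounded sets. If $\psi$ is a Schwartz function of integral $1$, and $f$ is smooth and non-zero on the support of $w$, then
$$
\lim_{P\to\infty}\int P\psi(PfC)\,|f|\,w\d x=\mu(w).
$$
\end{lemma}

\begin{proof}
The affine cone $\widehat X$ is canonical, since blowing up its vertex has discrepancy $n-4$. So the pair $(\A^n,\widehat X)$ is canonical \cite[Theorem 7.9]{Ko}. Take a log resolution which is an isomorphism off the singular locus. In a real chart, up to units,
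$$
fC=y_0^{a}\prod_{i\ge1}y_i^{N_i},\qquad {\rm d}x=\prod_{i\ge1}|y_i|^{k_i}\d y,
$$
with $a\in\{0,1\}$ and $k_i\ge N_i$. If $a=1$, replace $y_0$ by the variable $fC$. The remaining density is bounded, and dominated convergence gives the Leray integral on $y_0=0$. If $a=0$, the set $|fC|\le\eta$ has measure $o(\eta)$, and the chart contributes nothing in the limit.
\end{proof}

Since $n\ge10$, the form $C$ has a non-trivial zero over every $\Q_p$ \cite[Chapter 18]{DavB}. If this zero is singular, a general line through it gives a nonsingular zero. So $\sigma_p>0$ whenever the limit exists. Likewise $\mu\ne0$.

\section{Proof of Theorem \ref{thm2}}

The first lemma goes back to Davenport \cite{Dav}; see also \cite[\S3]{BBGW}.

\begin{lemma}\label{tangent}
Let $M(x)$ be a symmetric matrix of linear forms, of rank at most $r$ on a variety $Z$ and of rank $r$ at a smooth point $z\in Z$. Then for every $v\in T_zZ$ the quadratic form $M(v)$ vanishes on $\ker M(z)$.
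\end{lemma}

\begin{proof}
Put $M(z)$ in block form with a nonsingular $r\times r$ block and zeros elsewhere. Differentiate, in the direction $v$, the minors of order $r+1$ bordering this block.
\end{proof}

\begin{lemma}\label{hyper}
If $M(x)$ is defined over $\Q$, has generic rank at least $5$ and is not regular, then it has rank at most $2$ on a rational hyperplane.
\end{lemma}

\begin{proof}
A general projective line meets the locus of rank at most $2$ only once, since otherwise the generic rank would be at most $4$. So the part of this locus of codimension one is a single hyperplane.
\end{proof}

\begin{lemma}\label{rank4}
Let $\mathcal Q$ be an $11$-dimensional space of rational quadratic forms of rank at most $4$. Suppose that no $4$-dimensional subspace has a common rational linear factor. Then $\mathcal Q\subset(x_1,x_2)$ for two rational linear forms $x_1,x_2$.
\end{lemma}

\begin{proof}
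Take a member of maximal rank $r\le4$. By Lemma \ref{tangent}, all members have the shape
$\big(\begin{smallmatrix}A&E\\E^T&0\end{smallmatrix}\big)$ with $A$ of order $r$, and the chosen one has $A=A_0$, $E=0$. The rank condition gives $E^TA^{-1}E=0$ whenever $A$ is invertible.

Let $\mathcal E$ be the space of blocks $E$, and let $\mathcal A$ be the space of members with $E=0$. By perturbing a member of $\mathcal A$, we see that the image of every $E\in\mathcal E$ is totally isotropic for $A^{-1}$, for every invertible $A\in\mathcal A$. A plane of linear forms can be totally isotropic for $A^{-1}$ only if $r=4$, and it is so exactly when $A$ lies in the ideal it generates. If one plane has this property for all invertible $A\in\mathcal A$, it follows that
\begin{equation}\label{dimE}
\dim\mathcal A\le7,\qquad\dim\mathcal E\ge4.
\end{equation}

Let $W$ be the sum of the images of all the $E$. If $W\subset\langle x_1\rangle$, setting $x_1=0$ leaves forms in three variables, so $x_1$ divides a subspace of dimension $5$. Hence $\dim W\ge2$. If every $E$ has rank at most one, the non-zero $E$ therefore share a kernel. Then $\mathcal E\simeq W$ and $W$ is a totally isotropic plane, contrary to \eqref{dimE}.

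So some $E_1$ has as its image a plane $W_1=\langle x_1,x_2\rangle$, and \eqref{dimE} holds. For $E\in\mathcal E$ the matrix $E_1^TA_0^{-1}E$ is skew and kills $\ker E_1$, so it lies in a fixed line. It vanishes exactly when the image of $E$ lies in $W_1$. This therefore happens on a subspace of $\mathcal E$ of codimension at most one.

If it fails for some $E_2$, then the image $W_2$ of $E_2$ is a plane with $W_1\cap W_2=0$. The same argument applied to $E_2$ then gives $\dim\mathcal E\le2$, which is impossible. Hence $W=W_1$, and the general member of $\mathcal Q$ lies in $(x_1,x_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} when $b\ge2$]
Let $C$ vanish on a rational $\Lambda$ of dimension $n-2\ge36$. If $b=3$, take $\Lambda$ inside the hyperplane attaining $b$; the corresponding member of the pencil $M_\Lambda$ then has rank at most $2$.

For $k$ in the common kernel of the pencil, $\Gamma(k,\cdot,\cdot)$ is a form in the two equations of $\Lambda$. So this kernel has dimension at most $3$. If every member has rank at least $13$, we are in type (V). A member of rank $r_0\le12$ must be rational, since otherwise it and a conjugate would have a common kernel of dimension at least $12$.

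Let $t=0$ be the hyperplane belonging to such a member, chosen as above if $b=3$, and let $\Lambda_1$ be its kernel. Then $M_{\Lambda_1}=tM_1$. The radical of $M_1$ has dimension at most $r_0+3$, so $M_1$ has rank at least $36-2r_0-3\ge9$. We are in type (IV)(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} when $b=1$]
Suppose that $C$ is not of type (I). Then for some $r$, the Zariski closure of the integer points at which the Hessian has rank $r$ has a component of codimension $c\le16-r$. Choose on it a smooth rational point of rank $r$. Let $T$ be the tangent space there and $K$ the kernel of the Hessian.

By Lemma \ref{tangent}, $\Gamma(T,K,K)=0$. So $\Lambda:=K\cap T$ satisfies $\Gamma(K+T,\Lambda,\Lambda)=0$. Let $\ell$ be the dimension of the space of matrices $M_\Lambda(x)$, and $\rho$ their generic rank. Since $\ell\le{\rm codim}(K+T)$, we have
$$
\dim\Lambda\ge n-16+\ell .
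$$

If $\rho\ge13$ and $M_\Lambda$ is regular, we are in type (II)(a). If $\rho\ge13$ and it is not, take the hyperplane $t=0$ of Lemma \ref{hyper}. Let $\Lambda_1$ be the kernel of $M_\Lambda$ at a general rational point of it. Lemma \ref{tangent} gives $M_{\Lambda_1}=tM_1$, of rank at least $\rho-4\ge9$, and we are in type (IV)(a). We are also in type (IV)(a) if $\ell=1$ and $\rho\ge9$.

In all other cases $\rho-\ell\le10$. The kernel $\Lambda_1$ of a general rational $M_\Lambda(x)$ then has dimension at least $n-26\ge12$, and $M_{\Lambda_1}=0$ by Lemma \ref{tangent}. So
$$
C=\sum_{j\le12}y_jQ_j(x)+C_0(x),
$$
and the $Q_j$ are independent because $X$ is not a cone. If a $4$-dimensional subspace of their span has a common rational factor $t$, we are in type (IV)(b).

Otherwise, either we are in type (III) or Lemma \ref{rank4} applies. In the latter case $C$ has the shape in (II)(b), with $y\in\Q^{11}$. For rational $s\ne0$, the restrictions of the eleven quadratic forms to the hyperplane $(x_1,x_2)=\lambda s$ are the entries of $\lambda U(s)z+\lambda^2L(s)$. They span a space of dimension at least $8$, so $U(s)$ has rank at least $7$.
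\end{proof}

\section{Quadratic sums with large coefficients}\label{quad}

\subsection{Preliminaries}
For a real symmetric matrix $A$ of order $m$, define $\vartheta(A)>0$ by
$$
\vartheta(A)^2:=B^{-m}\#\{k\in\Z^m:\ |k|\le B,\ \|Ak\|\le1/B\}.
$$
For any real matrix $A$ and vector $\xi$, covering by boxes and taking differences gives
\begin{equation}\label{cover}
\sum_{|k|\ll B}(1+B\|Ak+\xi\|)^{-N}\ll\#\{|k|\le B:\ \|Ak\|\le1/B\}.
\end{equation}
One Weyl differencing therefore yields
\begin{equation}\label{weyl}
\sum_yW(y/B)\,\e(\tfrac12y^TAy+\xi\cdot y)\ll B^m\vartheta(A),
\end{equation}
uniformly in $\xi$ and in smooth weights $W$ with bounded support and derivatives.

Fix a smooth even $\omega$ supported in $|y|\le1$, with $\widehat\omega\ge0$ everywhere and $\widehat\omega\ge1$ on $|y|\le1$. By Poisson summation,
\begin{equation}\label{fejer}
1_{\|\xi\|\le1/T}\le T^{-m}\sum_{y\in\Z^m}\omega(y/T)\,\e(\xi\cdot y).
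\end{equation}

For $1\le S\le B$ put
$$
R_S(\alpha):=\min_{q\ge1}\,(q+SB^2\|q\alpha\|).
$$
By Dirichlet's theorem $R_S(\alpha)\le2BS^{1/2}$. In $\R/\Z$, each $q$ contributes measure $O(R/(SB^2))$ to the set where $R_S\le R$.

For an integer matrix $M$ of rank at least $j$, let $H_j(M)$ be the largest absolute value of its $j\times j$ minors, divided by their greatest common divisor.

\subsection{A single matrix}

\begin{lemma}\label{point}
Let $M$ be a symmetric integer matrix with entries $O(S)$, and let $\Delta\ne0$ be one of its minors of order $r$. Suppose that $R=R_S(\alpha)$ is attained at $q$, and put
$$
K:=\min(R,B^2/R),\qquad E:=\min(K,q/(q,\Delta)).
$$
Then for $1\le j\le r$,
$$
\vartheta(\alpha M)^2\ll\min\big\{E^{-r},\ (S/R)^r,\ E^{j-r}(S/K)^jH_j(M)^{-1}\big\}.
$$
\end{lemma}

\begin{proof}
Let $M$ have order $m$, and write $\alpha=a/q+\theta$ with $(a,q)=1$ and $R=q(1+SB^2|\theta|)$. For a small constant $c$, Davenport's shrinking lemma \cite[Lemma 12.6]{DavB} gives
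$$
\vartheta(\alpha M)^2\ll K^{-m}\#\{|k|\le cK:\ \|\alpha Mk\|\le cK/B^2\}.
$$
For these $k$, both $|\theta Mk|$ and $cK/B^2$ are less than $1/(2q)$. Hence $q\mid Mk$ and $|\theta Mk|\le cK/B^2$. So $k$ lies in the lattice $\mathcal L:=\{k:q\mid Mk\}$ and satisfies $|k|_*\ll K$, where
$$
|k|_*:=\max\Big(|k|,\frac{R}{qS}|Mk|\Big).
$$
Let $\lambda_1,\dots,\lambda_m$ be the successive minima of $\mathcal L$ for this norm. Since $q\Z^m\subset\mathcal L$, we have $1\le\lambda_i\ll R$. The number of lattice points of norm at most $V$ is $\asymp V^m/\Pi(V)$, where $\Pi(V):=\prod_i\min(V,\lambda_i)$. Thus $\vartheta(\alpha M)^2\ll\Pi(K)^{-1}$.

The $m-r$ coordinates of $k\in\mathcal L$ outside the columns of $\Delta$ determine the others modulo $q/(q,\Delta)$. So there are $O(E^{m-r})$ points of norm at most $E$, and $\Pi(K)\ge\Pi(E)\gg E^r$. This is the first bound.

A point of $\mathcal L$ of norm less than $R/S$ lies in $\ker M$. So at least $r$ of the minima are at least $R/S$. As $R/S\ll K$, the second bound follows.

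Let $d_1\mid d_2\mid\cdots$ be the elementary divisors of $M$. Since $d_r\mid\Delta$, the index of $\mathcal L$ is at least $q^jE^{r-j}/(d_1\cdots d_j)$. The unit ball of $|\cdot|_*$ has volume $O((qS/R)^j/|D|)$, for any non-zero minor $D$ of order $j$. By Minkowski's second theorem,
$$
\lambda_1\cdots\lambda_m\gg E^{r-j}(R/S)^jH_j(M).
$$
If fewer than $j$ minima exceed $K$, then $\Pi(K)\gg(K/R)^j\lambda_1\cdots\lambda_m$. Otherwise $\Pi(K)\ge(K/E)^j\Pi(E)\gg K^jE^{r-j}$. Since $H_j(M)\ll S^j$, the third bound holds in both cases.
\end{proof}

For the rest of this section, $(r,S)$ is either $(13,B)$ or $(5,B^{1/5})$.

\begin{lemma}\label{mean}
If $M$ is a symmetric integer matrix of rank at least $r$ with entries $O(S)$, then
$$
\int_0^1\vartheta(\alpha M)^{99/100}\d\alpha\ll B^{-2+\ve}H_3(M)^{-1/3}.
$$
\end{lemma}

\begin{proof}
Put $\Omega:=SH_3(M)^{-1/3}\gg1$, and fix a minor $\Delta\neq0$ of order $r$. Restrict $R$ and $E':=q/(q,\Delta)$ to dyadic ranges. There are $O(E'B^\ve)$ choices for $q$, so the corresponding $\alpha$ have measure $O(E'RB^\ve/(SB^2))$. It suffices to show that
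$$
E'R\,\vartheta^{99/100}\ll\Omega .
$$

Suppose that $E'\ge K$. Then $\vartheta\ll K^{-r/2}$. Also $R\ll K^3$ if $r=13$, and $R\ll K^{11/9}$ if $r=5$. In both cases $R^2\vartheta^{99/100}\ll1$.

Suppose that $E'=E<K$. Lemma \ref{point} gives
$$
\vartheta\ll E^{-(r-3)/2}(\Omega/K)^{3/2},\qquad
\vartheta\ll E^{-r/2},\qquad
\vartheta\ll(K/R)^\kappa,
$$
with $\kappa=13/4$ if $r=13$ and $\kappa=10$ if $r=5$. The last estimate is trivial for $R\le B$, and follows from $\vartheta\ll(S/R)^{r/2}$ for $R>B$. Multiply the three estimates with exponents $(\frac23,0,\frac4{13})$ if $r=13$, and $(\frac23,\frac2{15},\frac1{10})$ if $r=5$. The exponents sum to less than $99/100$, and the product is $O(\Omega/(ER))$.
\end{proof}

\subsection{A linear family}
Let $M(x)$ be a regular symmetric matrix of integral linear forms in $x\in\Z^\ell$, with $x\mapsto M(x)$ injective. Regularity forces $\ell\ge2$.

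\begin{lemma}\label{height}
For $V\ge1$, the sum of $H_3(M(x))^{-1/3}$ over those $|x|\le V$ for which $M(x)$ has rank at least $3$ is $O(V^{\ell-1+\ve})$.
\end{lemma}

\begin{proof}
We use a resultant, as in Ekedahl's sieve. Choose coprime cubic forms $F,G$ which are integer combinations of the $3\times3$ minors. Choose coordinates $x=(x_1,x')$ in which both contain $x_1^3$, and let $D(x')$ be their resultant in $x_1$. The points with $D(x')F(x)=0$ contribute $O(V^{\ell-1})$.

Fix $x'$ with $D(x')\ne0$. The greatest common divisor $g$ of the minors divides $D(x')$, so it takes $O(V^\ve)$ values. Fix $g$ as well. If $H_3(M(x))\le H^3$, then $g\mid F(x)$ and $F(x)\ll gH^3$.

Now $F$ is a cubic in $x_1$ with fixed leading coefficient. Consider its root nearest to $x_1$, over $\mathbb C$ and over $\overline\Q_p$ for each $p\mid g$. We find that $x_1$ lies in one of three intervals of length $O(g^{1/3}H)$, and in one of $O(g^\ve)$ classes to a modulus $\gg g^{1/3}$. So there are $O(HV^\ve)$ values of $x_1$. Summation over dyadic $H$ finishes the proof.
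\end{proof}

\begin{lemma}\label{family}
With $x$ running over those $|x|\le S$ for which $M(x)$ has rank at least $r$, we have
$$
\sum_x\int_0^1\vartheta(\alpha M(x))^{99/100}\d\alpha\ll S^{\ell-1}B^{-2+\ve}.
$$
If $\ell\ge3$ and $0<\eta<1/2$, then
$$
\sum_x\int_{R_S(\alpha)>B^\eta}\vartheta(\alpha M(x))\d\alpha\ll S^{\ell-1}B^{-2-\delta}.
$$
\end{lemma}

\begin{proof}
Write $x$ as a multiple of a primitive vector $x^*$. The heights $H_j(M(x))$ depend only on $x^*$. By Lemmas \ref{mean} and \ref{height}, the $x$ with $|x^*|\asymp V$ contribute
$$
\ll(S/V)V^{\ell-1}B^{-2+\ve}
$$
to the first sum. This proves the first claim, and disposes of $V\le SB^{-\eta/2}$ in the second. For larger $V$ we have $H_1(M(x))\gg SB^{-\eta/2}$. Lemma \ref{point} with $j=1$ then gives $\vartheta\ll B^{-\eta/4}$ on the range of integration. We apply this to the spare factor $\vartheta^{1/100}$.
\end{proof}

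\section{Proof of Theorem \ref{thm3} for types (I), (II) and (III)}

Let $F(\alpha):=\sum_{x\notin Y}w(x/B)\e(\alpha C(x))$ and $\mathfrak m:=\{\alpha:R_B(\alpha)>B^{1/10}\}$. We shall choose $Y$ so that
\begin{equation}\label{minor}
\int_{\mathfrak m}|F(\alpha)|\d\alpha\ll B^{n-3-\delta}.
\end{equation}
Here and later, $Y$ is empty or is a proper closed set invariant under translation by a non-zero subspace. So it does not contain the cone over $X$.

\subsection{Type (I)}
This case is classical \cite{DavB,DL}. Take $Y$ empty and put $R=R_B(\alpha)$. Two differencings and the shrinking lemma give, for $H\le B$,
$$
|F(\alpha)|^4\ll B^{4n+\ve}H^{-2n}\#\{|h|,|k|\le H:\ \|\alpha\Gamma(h,k,\cdot)\|\le H^2/B^3\}.
$$
For $H=cR^{1/2}$ with $c$ small, the definition of $R$ forces $\Gamma(h,k,\cdot)=0$. Thus $F(\alpha)\ll B^{n+\ve}R^{-17/8}$, and \eqref{minor} follows.

\subsection{Type (II)}
In case (a), choose coordinates $(x,v)$ such that $M:=M_\Lambda$ is an injective function of $x\in\Z^\ell$ alone. In case (b), put $\ell=2$, $v=(y,z)$ and $M=\big(\begin{smallmatrix}0&U\\U^T&0\end{smallmatrix}\big)$; this is regular by Lemma \ref{hyper}. Let $Y$ be the set where $M(x)$ has rank less than $13$.

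Let $F_x(\alpha)$ be the sum over $v$ with $x$ fixed. Then
$$
F_x(\alpha)\ll B^{n-\ell}\vartheta(\alpha M(x)).
$$
In case (a) this is \eqref{weyl}. In case (b), summing over $y$ and using \eqref{cover} leads to the number of $|z|\le B$ with $\|\alpha U(x)z\|\le1/B$. By \eqref{fejer} this is majorized by a smoothly weighted sum of $\e(\alpha y^TU(x)z)$, to which \eqref{weyl} applies.

If $\ell\ge3$, then \eqref{minor} follows from Lemma \ref{family}. If $\ell=2$, then $C(0,v)$ is not identically zero, because $b=1$. Weyl's inequality in a direction $v_0$ with $C(0,v_0)\ne0$ gives $F_x(\alpha)\ll B^{n-2-\delta}$ on $\mathfrak m$. We apply this to $|F_x|^{1/100}$, and the first part of Lemma \ref{family} to $|F_x|^{99/100}$.

\subsection{Type (III)}
Write $k=n-12$ and $Q(x)=(Q_1(x),\dots,Q_{12}(x))$, and let $Y=\{Q(x)=0\}$. Put
$$
T:=B^{1/5},\qquad\lambda:=B^{-1+\ve},\qquad\mathfrak n:=\{\alpha:R_T(\alpha)>B^{1/50}\}.
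$$
The sum over $y$ is negligible unless $\|\alpha Q(x)\|\le\lambda$. The next lemma allows us to shorten it from length $B$ to length $T$.

\begin{lemma}\label{short}
For every integer vector $v$ with $0<|v|\ll B^2$,
$$
{\rm meas}\{\alpha\in\mathfrak m:\|\alpha v\|\le\lambda\}\ll T\lambda\,{\rm meas}\{\alpha\in\mathfrak n:\|\alpha v\|\le1/T\}.
$$
\end{lemma}

\begin{proof}
Put $V=|v|$. The set on the left is covered by the intervals $|\alpha-j/V|\le\lambda/V$. Choose a point $\alpha_j$ of the set in each interval that meets it, and let $I_j$ be the interval of length $1/(TV)$ centred at $\alpha_j$. The $I_j$ are disjoint, and $\|\alpha v\|\le1/T$ on them. It suffices to show that at least half of each $I_j$ lies in $\mathfrak n$.

If $V\le B^{2-1/20}$, this holds because the complement of $\mathfrak n$ has measure $O(B^{1/25}/(TB^2))$. Let $V>B^{2-1/20}$, and suppose that $I_j\not\subset\mathfrak n$. Then $V\|q\alpha_j\|\ll B^{1/50}/T$ for some $q\le B^{1/50}$. Hence $V\|q\alpha_j\|=\|qV\alpha_j\|\le q\lambda$. This gives $R_B(\alpha_j)\ll B^{7/100+\ve}$, contrary to $\alpha_j\in\mathfrak m$.
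\end{proof}

Let $W\ge0$ be a smooth compactly supported majorant of the unit cube, and put
$$
\Theta_y(\alpha):=\sum_xW(x/B)\e(\alpha\,y\cdot Q(x)).
$$
By Lemma \ref{short} and \eqref{fejer}, the bound \eqref{minor} will follow from
\begin{equation}\label{dual}
\sum_{|y|\le T}\Big|\int_{\mathfrak n}\Theta_y(\alpha)\d\alpha\Big|\ll T^{11}B^{k-2-\delta}.
\end{equation}
The matrix of $y\cdot Q$ has generic rank at least $5$, and it is regular by Lemma \ref{hyper}. So \eqref{weyl} and Lemma \ref{family} deal with all $y$ for which the rank is at least $5$.

For the other $y$ we complete the integral to $[0,1]$. It is then bounded by $O(B^{k-2})$ plus a constant times the number of zeros $|x|\ll B$ of $y\cdot Q$. The value $y=0$ contributes $O(B^k)$, which is acceptable since $T^{11}=B^{11/5}$.

The $y$ in question lie on a proper subvariety containing no rational hyperplane. By Pila's theorem \cite{Pi}, an irreducible affine variety of dimension $d$ and degree at least $2$ has $O(T^{d-1/2+\ve})$ integer points of size at most $T$. So there are $O(T^{21/2+\ve})$ such $y$. If $y\cdot Q$ is irreducible over $\Q$, it has $O(B^{k-2+\ve})$ zeros, uniformly in $y$. This is \cite[Theorem 2]{HB02} for rank at least $3$, and is trivial for rank $2$. These $y$ are therefore acceptable.

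There remain the $y\neq0$ with $y\cdot Q=l_1l_2$, where the $l_i$ are integral, $|l_1|\ll T^{1/2}$ and $|l_1||l_2|\ll T$. By regularity, the pairs of non-zero complex linear forms whose product lies in the span of the $Q_j$ form a variety of dimension at most $11$. For a given rational $l_1$, the possible $l_2$ form a space of dimension $f\le3$. The $l_1$ with a given $f$ lie on a variety of dimension at most $11-f$. So the pairs with $|l_1|\asymp H$ number
$$
\ll H^{11-f}(T/H)^f\ll T^{11/2}.
$$
Each gives $O(B^{k-1})$ zeros. Since $T^{11/2}=B^{11/10}$, this proves \eqref{dual}.

\subsection{The major arcs}
Put
$$
S(a,q):=q^{-n}\sum_{x\bmod q}\e(aC(x)/q),\qquad I(\xi):=\int w(x)\e(\xi C(x))\d x,
$$
and $P=B^{1/10}$. The arcs $\alpha=a/q+\xi/B^3$ with $(a,q)=1$ and $q(1+|\xi|)\le2P$ are disjoint. On them $R_B(\alpha)=q(1+|\xi|)$ and
$$
F(\alpha)=B^nS(a,q)I(\xi)+O(B^{n-1}P).
$$
Thus \eqref{minor} implies, for every large $P$,
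$$
\sum_{q}\sum_{\substack{a\bmod q\\(a,q)=1}}\ \int_{P<q(1+|\xi|)\le2P}|S(a,q)I(\xi)|\d\xi\ll P^{-\delta}.
$$
So the singular integral converges absolutely, and so does the singular series, as we see by taking $w$ with $I(0)\ne0$. The series equals $\prod_p\sigma_p>0$, and the integral equals $\mu(w)$ by Lemma \ref{real}. This proves \eqref{main}, with a power saving. Since $\sum_p|A(p)|<\infty$, we also have \eqref{Ap}.

\section{Proof of Theorem \ref{thm3} for type (IV)}

Put $C'(u):=C(0,u)$ and $\mathscr L:=(\log B)^{b-1}$. For $t\ne0$ we split the equation $C=0$ into the congruence $t\mid C'(u)$ and the equation $C/t=0$.

\subsection{The congruence}
For a non-zero integral cubic form $C'$ in $k$ variables and $t\ge1$, let
$$
G(t,c):=t^{-k}\sum_{\substack{u\bmod t\\ t\mid C'(u)}}\e(c\cdot u/t),\qquad
g(t):=G(t,0),\qquad Z_p:=\sum_{j\ge0}g(p^j).
$$
By homogeneity, $G(t,c)$ is unchanged when $c$ is multiplied by a unit modulo $t$. Hence it is multiplicative in $t$. We extend it to an even function of $t$. As in Hooley's work \cite{Ho}, we shall obtain equidistribution of the roots by averaging over the modulus.

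\begin{lemma}\label{roots}
Suppose that the irreducible factors of $C'$ have multiplicities $e_i$, with sum $b$.

{\rm(i)} For fixed $q$, as $T\to\infty$,
$$
\sum_{\substack{t\le T\\(t,q)=1}}tg(t)\sim\kappa\prod_{p\mid q}Z_p^{-1}\cdot T(\log T)^{b-1},\qquad
\kappa:=\frac{\prod_p(1-1/p)^bZ_p}{(b-1)!\prod_ie_i!}>0.
$$

{\rm(ii)} Let $c\ne0$. Then $\sum_{t\le T}t|G(t,c)|\ll_cT$. If $b=1$, then also $\sum_{t\ge1}t^{1/20}|G(t,c)|\ll|c|$.
\end{lemma}

\begin{proof}
Counting along a direction in which $C'$ does not vanish gives $g(p^j)\ll p^{-j/3}$. Let $K_i$ be the field of definition of a geometric component of the $i$th factor, and let $\varrho_i(p)$ be the number of its prime ideals of norm $p$. The singular points modulo $p$ of the reduced hypersurface have density $O(p^{-2})$. The Lang--Weil estimate and Hensel's lemma therefore give, uniformly for $j\ge1$,
\begin{equation}\label{gp}
g(p^j)=p^{-1}\sum_{i:\,e_i\ge j}\varrho_i(p)+O(p^{-3/2}).
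\end{equation}
Hence $\sum g(t)t^{-s}$ is $\prod_i\prod_{j\le e_i}\zeta_{K_i}(1+js)$ times an Euler product which converges absolutely for $\Re s\ge-1/20$ and is positive at $s=0$. Now (i) follows from Delange's Tauberian theorem and Mertens' formula for the residues of the $\zeta_{K_i}$.

Let $p\nmid c$. For $j\ge2$, the set $\{p^j\mid C'\}$ differs by density $O(p^{-2})$ from a set defined modulo $p$. So $G(p^j,c)\ll\min(p^{-2},p^{-j/3})$. For $j=1$, averaging over the multiples of $c$ gives
$$
(p-1)G(p,c)=p^{1-k}\#\{u\bmod p:\ C'(u)\equiv c\cdot u\equiv0\}-g(p).
$$
Thus $G(p,c)\ll p^{-2}$, unless $c\cdot u$ divides $C'$ modulo $p$, in which case $|G(p,c)|\le1/(p-1)$. It follows that $t|G(t,c)|\le\sum_{d\mid t}h(d)$ for some $h\ge0$ with $\sum h(d)/d<\infty$. This gives the first claim of (ii).

If $b=1$, there is an integer vector $u_0\ll|c|$ with $c\cdot u_0=0$ and $C'(u_0)\ne0$. Every exceptional prime divides $c$ or $C'(u_0)$, and contributes a bounded Euler factor. This gives the second claim.
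\end{proof}

We need to allow a further modulus $q$. Write $t=t_1t_2$ with $t_1\mid q^\infty$, $t_1>0$ and $(t_2,q)=1$. Let $\phi(t,u)$ be bounded by $q$ and have period $t_1q$ in $u$. Let $G_\phi(t,c)$ be the mean over $u\bmod tq$ of
$$
1_{t\mid C'(u)}\,\phi(t,u)\,\e\big(c\cdot u/(tq)\big).
$$
By the Chinese remainder theorem, $|G_\phi(t,c)|\le q\,g(t_1)|G(t_2,c)|$. So for $c\neq0$,
\begin{equation}\label{twist}
\sum_{t\sim T}|G_\phi(t,c)|\ll_{q,c}1,\qquad
\sum_{t\sim T}|G_\phi(t,c)|\ll q^2|c|T^{-1/20}\quad\text{if }b=1 .
\end{equation}

\subsection{The exponential sums}
In case (a) let $Y=\{t=0\}$. In case (b), complete $t,z_1,z_2,z_3$ to a basis $(t,v')$ of the rational linear forms in $(t,v)$, using integral forms. Some positive multiple of $C_0$ is an integral form in $(t,v')$. Let $C''(v')$ be its restriction to $t=0$. This form is irreducible, and $t\mid C$ implies $t\mid C''(v')$. We let $Y=\{tC''=0\}$. In both cases define
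$$
F_t(\beta):=\sum_{\substack{(t,u)\notin Y\\ t\mid C(t,u)}}w\big((t,u)/B\big)\,\e\big(\beta C(t,u)/t\big).
$$

\begin{lemma}\label{Ft}
Let $R=R_1(\beta)$. For $T\le B$ we have
$$
\sum_{t\sim T}|F_t(\beta)|\ll B^{n-1}\mathscr LR^{-5/2}.
$$
In case (a) we even have $F_t(\beta)\ll g(t)B^{n-1}R^{-5/2}$.
\end{lemma}

\begin{proof}
Write $\beta=a/q+\theta$ and $R=qf$, where $f=1+B^2|\theta|$. Recall that $R\le2B$.

\emph{Case }(a). Fix all variables except $y\in\Lambda\cap\Z^n$, so that $C=tQ(y)+L\cdot y+C_0$ with $Q$ a fixed nonsingular form. Suppose that $t\mid C$ is soluble in $y$. It is then equivalent to a congruence $L'\cdot y+C_0'\equiv0\bmod t'$, where $t'\mid t$ and $(L',t')=1$. Detecting it by additive characters, we bound the sum over $y$ by
$$
\frac1{t'}\sum_{j\bmod t'}|\Theta(\xi_0+jL'/t')|,\qquad
\Theta(\xi):=\sum_yW(y/B)\,\e(\beta Q(y)+\xi\cdot y),
$$
for some vector $\xi_0$ and smooth weight $W$. Apply Poisson summation modulo $q$. The Gauss sums are $O(q^{9/2})$, and
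$$
\int W(y)\,\e(B^2\theta Q(y)+\eta\cdot y)\d y\ll f^{-9/2}(1+|\eta|/f)^{-N}.
$$
Therefore
$$
\Theta(\xi)\ll B^9R^{-9/2}(1+B\|q\xi\|/R)^{-N}.
$$
As in \eqref{cover}, the sum of the last factor over $j$ is $O(J)$, where $J$ counts the $j\bmod t'$ with $\|qjL'/t'\|\le R/B$.

Let $d=(q,t')$ and $t''=t'/d$. Then $J/d$ is at most the number of multiples of $L'$ modulo $t''$ which have a representative of size at most $R/d$. If $t''>2(R/d)^2$, all these representatives are parallel, since their $2\times2$ minors are divisible by $t''$. Otherwise there are at most $2(R/d)^2$ multiples in all. In either case $J\ll R^2$, and the sum over $y$ is $O(B^9R^{-5/2}/t')$.

Now $1/t'$ is the density of the $y$ with $t\mid C$, and $|t|\le B$. Summing over the other variables gives the bound for $F_t$. Lemma \ref{roots}(i) then gives the bound for the sum over $t$.

\emph{Case }(b). Summation over $y$ gives
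$$
\sum_{t\sim T}|F_t(\beta)|\ll B^3\sum_{t\sim T}\ \sum_{\substack{|v'|\ll B\\ t\mid C''(v')\ne0}}(1+B\|\beta z\|)^{-N}.
$$
By the divisor bound, \eqref{cover}, and Lemma \ref{point} for the identity matrix of order $3$, this is $O(B^{n-1+\ve}R^{-3})$. So we may assume that $R\le B^\delta$, with $\delta$ as small as we please.

The terms with $q\nmid z$ are now negligible. For $q\mid z$ the summand is $O(W(v'/B))$, where $W\ge0$ is a fixed cut-off multiplied by $(1+f^2(z_1^2+z_2^2+z_3^2))^{-2}$. We have $\widehat W(0)\ll f^{-3}$ and $\widehat W(\xi)\ll(1+|\xi|/f)^{-N}$. Drop the condition $C''\ne0$ and apply Poisson summation, with $\phi=1_{q\mid z}$ and with $C''$ in place of $C'$. We obtain the bound
$$
B^{n-1}\sum_{t\sim T}\sum_c\big|G_\phi(t,c)\widehat W\big(cB/(tq)\big)\big|.
$$
The terms $c\ne0$ are negligible if $T\le B^{1/2}$. Otherwise they contribute $O(B^{n-1-1/40}R^{O(1)})$ by \eqref{twist}, which is acceptable for small $\delta$. For $c=0$, Lemma \ref{roots}(i) gives
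$$
\sum_{t\sim T}G_\phi(t,0)\ll\sum_{t_1\mid q^\infty}\min(g(t_1),q^{-3})\ll q^{-3+\ve}.
$$
So this term contributes $O(B^{n-1}R^{-3+\ve})$.
\end{proof}

\subsection{Truncation}
Fix an even Schwartz function $\psi$ such that $\widehat\psi$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $1\le P\le B^{1/10}$ put
$$
\chi(\beta):=\sum_{q\le P}\ \sum_{\substack{a\in\Z\\(a,q)=1}}\widehat\psi\big(SB^2(\beta-a/q)/P\big).
$$
Then $1-\chi$ is bounded, and vanishes where $R_S\le P$. For $m\in\Z$,
\begin{equation}\label{kernel}
\int_0^1\chi(\beta)\e(\beta m)\d\beta=\frac P{SB^2}\,\psi\Big(\frac{Pm}{SB^2}\Big)\sum_{q\le P}c_q(m).
\end{equation}

In this section we take $S=1$. The left side of \eqref{main} is $\sum_{t\neq0}N_t$, where $N_t:=\int_0^1F_t$. Define
$$
N_t(P):=\frac P{B^2}\sum_{q\le P}\ \sum_{u:\,t\mid C}c_q(C/t)\,\psi\Big(\frac{PC}{tB^2}\Big)w\big((t,u)/B\big).
$$
Lemma \ref{Ft} and \eqref{kernel} give
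\begin{equation}\label{trunc}
\sum_{t\sim T}|N_t-N_t(P)|\ll B^{n-3}\mathscr LP^{-1/2}.
\end{equation}
In case (b) we have restored the points with $C''=0$. There are $O(B^{n-3/2+\ve})$ of them by Pila's theorem, so their contribution is absorbed in this bound.

Consider a line in a fixed integral direction $u_0$ with $C'(u_0)\ne0$. For $V\ge1$, the inequality $|C|\le V|t|B^2$ holds only on three intervals of length $O((V|t|B^2)^{1/3})$, and $(|t|B^2)^{1/3}\ge|t|$. Applying this in each class modulo $t$, we get
$$
N_t(P)\ll P^3g(t)B^{n-3}(|t|/B)^{1/3}.
$$
The choice $P=(B/T)^{1/12}$ now shows that
$$
\sum_{t\sim T}|N_t|\ll B^{n-3}\mathscr L(T/B)^{1/24}.
$$
Since $\mu\{t=0\}=0$, it is enough to prove \eqref{main} for weights vanishing near $t=0$.

\subsection{The main term}
Fix such a weight, and fix $P$. Put $\phi=c_q(C/t)$, which equals $c_q(C/t_1)$ when $t\mid C$. Poisson summation gives
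$$
N_t(P)=B^{n-3}\sum_{q\le P}\sum_cG_\phi(t,c)\,\widehat W_{t/B}\big(cB/(tq)\big),
$$
where $W_\xi(u):=P\psi(PC(\xi,u)/\xi)w(\xi,u)$. Here $|t|\asymp B$, and the Fourier transform is $O((1+|c|)^{-N})$. The sum of $|G_\phi(t,c)|$ over these $t$ is $O(\mathscr L)$ uniformly in $c$. By \eqref{twist} it is $o(\mathscr L)$ for each $c\ne0$. So only $c=0$ contributes.

Write $a(t,q):=G_\phi(t,0)$. By the Chinese remainder theorem and the homogeneity of $C$,
$$
a(t,q)=\prod_pa(p^{v_p(t)},p^{v_p(q)}),\qquad a(t,1)=g(t).
$$
We sum over $t_2$ by Lemma \ref{roots}(i) and partial summation, and then over $t_1$ by dominated convergence. This gives
\begin{equation}\label{limit}
\lim_{B\to\infty}\frac{\sum_tN_t(P)}{B^{n-3}\mathscr L}
=\kappa\sum_{q\le P}\ \prod_{p^f\|q}\Big(Z_p^{-1}\sum_{j\ge0}a(p^j,p^f)\Big)\int P\psi(PC/t)\frac{w}{|t|}\d t\d u .
\end{equation}

In case (a), letting $B\to\infty$ in the second bound of Lemma \ref{Ft}, with $\beta$ rational and a weight that does not vanish on $t=0$, gives $a(p^j,p^f)\ll g(p^j)p^{-3f/2}$. In case (b), averaging over $y$ forces $p^f\mid z$, so $a(p^j,p^f)\ll p^f\min(p^{-j/3},p^{-3f})$. In both cases
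$$
\sum_{j\ge0}\sum_{f\ge1}|a(p^j,p^f)|\ll p^{-3/2}.
$$
So the sum over $q$ in \eqref{limit} converges absolutely as $P\to\infty$. Sorting the solutions modulo $p^k$ by $v_p(t)$, we find
\begin{equation}\label{local}
\frac{\#\{x\bmod p^k:p^k\mid C\}}{p^{k(n-1)}}=\Big(1-\frac1p\Big)\sum_{j<k}\ \sum_{f\le k-j}a(p^j,p^f)+g(p^k).
\end{equation}
Hence $\sigma_p=(1-1/p)\sum_{j,f\ge0}a(p^j,p^f)$. By Lemma \ref{real}, the right side of \eqref{limit} tends to
$$
\kappa\prod_p\frac{\sigma_p}{(1-1/p)Z_p}\cdot\mu(w)=\mathscr C\mu(w).
$$
The product on the left converges absolutely and has positive factors. Together with \eqref{trunc}, this proves \eqref{main}.

Finally, \eqref{local} with $k=1$ gives $A(p)=g(p)-1/p+O(p^{-3/2})$. So \eqref{Ap} follows from \eqref{gp}.

\section{Proof of Theorems \ref{thm3} and \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{thm3} for type {\rm(V)}]
Take coordinates $(x,y)\in\Z^2\times\Z^{n-2}$ with $Y=\Lambda=\{x=0\}$. Write $x=ts$ with $t\ge1$ and $s$ primitive, and let $S$ be the Euclidean length of $s$. Then $C=t\,Q_s(t,y)$, where $Q_s$ is an integral quadratic form whose Hessian in $y$ is $M:=M_\Lambda(s)$.

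The minors of order $13$ are binary forms in $s$ with no common non-trivial zero. So their greatest common divisor is bounded, and $H_{13}(M)\gg S^{13}$. Lemma \ref{point} with $j=r=13$ gives
$$
\vartheta(\beta M)\ll K^{-13/2}\ll R_S(\beta)^{-13/6}.
$$
By \eqref{weyl} and \eqref{kernel}, the weighted number of zeros with given $(s,t)$ is $O(B^{n-4}/S)$, and equals
$$
\frac P{SB^2}\sum_{q\le P}\sum_yc_q(Q_s)\,\psi\Big(\frac{PQ_s}{SB^2}\Big)w\big((ts,y)/B\big)+O\Big(\frac{B^{n-4}}{SP^{1/6}}\Big).
$$
The sum of $1/S$ over $tS\le\eta B$ is $O(\eta B\log B)$ for $0<\eta\le1$. So we may assume that $w$ vanishes near $x=0$, and the error terms total $O(P^{-1/6}B^{n-3}\log B)$.

For fixed $P$, the main term above is
$$
\frac{B^{n-4}}S\Big\{W(ts/B)\sum_{q\le P}a_q(s,t)+o(1)\Big\},
$$
where $a_q(s,t)$ is the mean of $c_q(Q_s(t,y))$ over $y\bmod q$, and
$$
W(x):=\int P\psi\big(PC(x,y)/|x|_2\big)w(x,y)\d y,
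$$
with $|x|_2$ the Euclidean length. The usual bound for Gauss sums gives $a_q(s,t)\ll q^{-11/2}$. Let $a_q$ be the mean of $a_q(s,t)$ over all $t$ and all primitive $s$ modulo $q$.

We sum first over $t$, and then over the primitive $s$. The latter have density $1/\zeta(2)$, and are equidistributed in angle and among the primitive classes modulo $q$. In polar coordinates the total is seen to be
$$
\Big\{\frac1{\zeta(2)}\sum_{q\le P}a_q\int\frac{W(x)}{|x|_2}\d x+o(1)\Big\}B^{n-3}\log B .
$$
As $P\to\infty$, the integral tends to $\mu(w)$ by Lemma \ref{real}.

Let $d_j$ be the $p$-adic mean of $\sum_fa_{p^f}(s,t)$ over primitive $s$ and over $t$ with $v_p(t)=j$. Under these conditions $ts$ is uniformly distributed among the vectors of valuation $j$. Therefore
$$
\sum_{f\ge0}a_{p^f}=\Big(1-\frac1p\Big)\sum_{j\ge0}\frac{d_j}{p^j},\qquad
\sigma_p=\Big(1-\frac1{p^2}\Big)\sum_{j\ge0}\frac{d_j}{p^j}.
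$$
As $a_q$ is multiplicative, $\zeta(2)^{-1}\sum_qa_q=\prod_p(1-1/p)\sigma_p=\mathscr C>0$. This proves \eqref{main}. Separating the points with $p\mid x$ gives $A(p)=1/p+O(p^{-2})$, whence \eqref{Ap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Theorems \ref{thm2} and \ref{thm3}, the formula \eqref{main} holds with $\mathscr C>0$. So the normalized counting measures converge vaguely to $\mathscr C\mu$.

The measure $\mu$ is homogeneous of degree $n-3$, so it gives no mass to the sphere $\nu=1$. Nor does it give mass to the cone over any proper closed subset of $X$. The formula for $N_U^*(B)$ follows, for every dense open $U$ avoiding $Y$. M\"obius inversion, and the identification of $x$ with $-x$, give the formula for $N_U(B)$.

Finally, comparing \eqref{Ap} with Lemma \ref{class} shows that $r(X)=b_0$. By Lemma \ref{crepant}, $X$ is canonical and $r(X)+\gamma(X)=b$.
\end{proof}

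\end{document}
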